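\documentclass{amsart}
\usepackage{amssymb,latexsym}
\usepackage{amsfonts}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\statement}[2]{\par\medskip\noindent{\bf #1.} {\it #2}\par\medskip}

\begin{document}
\title[Optimal approximate Hermitian-Einstein structures]{The optimal rate of approximate Hermitian-Einstein structures on semi-stable Higgs bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a semi-stable, non-poly-stable Higgs bundle over a compact K\"ahler manifold, the error in the Hermitian-Einstein equation along Donaldson's heat flow has exact order $1/t$. The graded sheaf may have arbitrary singularities. We also determine the rate for unstable Higgs bundles, and prove a {\L}ojasiewicz inequality with optimal exponent that remains valid in the presence of bubbling. Examples show that the weights of Haiden, Katzarkov, Kontsevich and Pandit do not describe the flow when the graded sheaf is singular.
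\end{abstract}

\maketitle

\section{Introduction}

Throughout, $(M,\omega)$ is a compact connected K\"ahler manifold of complex dimension $n$ and volume $V$. A Higgs bundle on $M$ is a holomorphic vector bundle $E$, of rank $r$ say, with a holomorphic form $\theta\in\Omega^{1,0}(\End E)$ such that $\theta\wedge\theta=0$. Write $\mu=\deg/\rank$ for the slope. One calls $(E,\theta)$ stable (semi-stable) when $\mu(S)<\mu(E)$ ($\le$) for all $\theta$-invariant sub-sheaves with $0<\rank S<r$. It is poly-stable when it is a direct sum of stable objects of equal slope. For a Hermitian metric $H$ put
\begin{equation}
\Phi(H)=\sqrt{-1}\Lambda_\omega(F_H+[\theta,\theta^{*H}])-\lambda_E\,Id,\qquad \lambda_E=\frac{2\pi}{V}\mu(E).
\end{equation}
The Hermitian-Einstein equation is $\Phi(H)=0$. By the work of Narasimhan-Seshadri \cite{NS}, Donaldson \cite{Do}, Uhlenbeck-Yau \cite{UY}, Hitchin \cite{Hi} and Simpson \cite{Si}, it has a solution exactly when $(E,\theta)$ is poly-stable.

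Semi-stability corresponds to approximate Hermitian-Einstein structures, that is, to the existence of metrics with $\max_M|\Phi(H)|_H$ arbitrarily small. For $\theta=0$ this is due to Kobayashi \cite{Ko} on projective manifolds and to Jacob \cite{Ja1} on K\"ahler manifolds. For Higgs bundles, Bruzzo and Gra\~na Otero \cite{BO} showed that such metrics force semi-stability. Li and Zhang \cite{LZ1} proved the converse by showing that $\max_M|\Phi(H(t))|\to0$ along Donaldson's heat flow
\begin{equation}\label{flow}
H^{-1}\frac{\partial H}{\partial t}=-2\Phi(H),\qquad H(0)=H_0,
\end{equation}
which exists for all time \cite{Si}. Their theorem has been extended to reflexive Higgs sheaves \cite{LZZ} and to Gauduchon manifolds \cite{NZ}. The limit of the flow on unstable bundles was identified in \cite{DW,Ja2,Sib,LZ2}; see \cite{CLZZ} for the non-K\"ahler case.

These results are qualitative. For $\theta=0$, Jacob's lower bound on Donaldson's functional gives the rate $o(t^{-1/2})$. Precise asymptotics are known when the flow does not bubble. On Riemann surfaces, R{\aa}de \cite{Ra} and Wilkin \cite{Wi} obtained convergence from {\L}ojasiewicz inequalities, and Haiden, Katzarkov, Kontsevich and Pandit \cite{HKKP} expanded $\log H(t)$ in iterated logarithms of $t$. Lam \cite{La} recently proved this expansion in all dimensions for semi-stable holomorphic bundles whose Jordan-H\"older graded sheaf is locally free. Our main theorem gives the exact rate with no assumption on the graded sheaf.

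\statement{Theorem 1}{Let $(E,\theta)$ be a semi-stable Higgs bundle on $(M,\omega)$ and let $H(t)$ solve (\ref{flow}). If $(E,\theta)$ is not poly-stable, there are constants $c,C>0$ such that
\begin{equation}
\frac ct\le\max_M|\Phi(H(t))|_{H(t)}\le\frac Ct\qquad\text{for all }t\ge1.
\end{equation}
If it is poly-stable, then $\max_M|\Phi(H(t))|_{H(t)}$ decays exponentially.}

In particular, approximate Hermitian-Einstein metrics can be taken of polynomial size, and no smaller.

\statement{Corollary 2}{Let $(E,\theta)$ be semi-stable and fix $H_0$. There is $C$ such that for each $0<\epsilon\le\frac12$ some metric $H$ satisfies
\[
\max_M|\Phi(H)|_H<\epsilon,\qquad \epsilon^{C}H_0\le H\le\epsilon^{-C}H_0 .
\]
If $(E,\theta)$ is not poly-stable, there is $c>0$ such that $\max_M|\Phi(H)|_H<\epsilon$ and $L^{-1}H_0\le H\le LH_0$ imply $L\ge c\,\epsilon^{-1/2}$.}

Theorem 1 is a case of a result for all Higgs bundles. Let $0=E_0\subset\dots\subset E_l=E$ be the Harder-Narasimhan filtration of $(E,\theta)$. Put $Q_i=E_i/E_{i-1}$ and $\nu_i=\frac{2\pi}{V}(\mu(Q_i)-\mu(E))$. Let $\vec\mu=(\mu_1\ge\dots\ge\mu_r)$ list each $\nu_i$ with multiplicity $\rank Q_i$. Write $\pi_S$ for the $H(t)$-orthogonal projection onto a saturated sub-sheaf $S$, and set
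\[
\Psi=\sum_i\nu_i(\pi_{E_i}-\pi_{E_{i-1}}).
\]
Let $\vec\lambda=(\lambda_1\ge\dots\ge\lambda_r)$ be the eigenvalues of $\Phi=\Phi(H(t))$, and let $\|\cdot\|$ denote the $L^2$ norm at time $t$.

\statement{Theorem 3}{Let $(E,\theta)$ be any Higgs bundle on $(M,\omega)$ and let $H(t)$ solve (\ref{flow}).

(1) If every Higgs sheaf $Q_i^{**}$ is poly-stable, then $\|\Phi-\Psi\|\le Ce^{-ct}$.

(2) Otherwise, for all large $t$,
\[
\frac ct\le\|\vec\lambda-\vec\mu\|\le\|\Phi-\Psi\|\le\frac Ct .
\]}

The upper bounds come from the next theorem. Recall that (\ref{flow}) is gauge equivalent to the Yang-Mills-Higgs flow $(A(t),\theta(t))$ on $(E,H_0)$. Put
\[
\cE(t)=\|\Phi\|^2-V|\vec\mu|^2,\qquad W=(\overline\partial_E+\theta)\Phi .
\]

\statement{Theorem 4}{For any Higgs bundle on $(M,\omega)$ and all large $t$,
\begin{equation}\label{loj}
\cE(t)^{3/4}\le C\|W(t)\|,\qquad \cE(t)\le Ct^{-2}.
\end{equation}
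The Yang-Mills-Higgs flow has finite length in $L^2$. Without passing to a subsequence or changing gauge, it converges at the rate $O(t^{-1/2})$ in $L^2(M)$, and at the same rate uniformly on compact sets outside a closed set of Hausdorff codimension at least $4$.}

In case (2) of Theorem 3 the exponent $3/4$ cannot be lowered, since a smaller one would give faster decay.

The usual proof of a {\L}ojasiewicz inequality works in a slice around a smooth limit, and bubbling rules this out. Our argument is topological. If $\|W\|$ is small compared with a gap between the eigenvalues of $\Phi$, then the corresponding eigenbundle is defined outside a small set. We show that its degree lies in a fixed finite set, up to an error quadratic in $\|W\|$. This is possible because the curvature concentrates in codimension four at every scale, while the first Chern class is determined by a three-skeleton.

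The authors of \cite{HKKP} anticipate that their expansion extends to higher dimensions away from codimension two. Lam \cite{La} expects that, for a singular graded sheaf, its weights are those of the lattice of sub-objects modulo sheaves supported in codimension two. The following examples show that these are not the right weights.

\statement{Theorem 5}{For $m\ge1$ let $Z_m\subset\mathbb P^2$ be the subscheme with ideal $(z_1,z_2^m)$ in an affine chart. Let
\[
0\to\mathcal O\stackrel{\sigma}{\longrightarrow}E\to\mathcal I_{Z_m}\to0
\]
be a locally free extension, and take $\theta=0$. Then $E$ is semi-stable, and every solution of (\ref{flow}) satisfies
\[
\max_M|\sigma|^2_{H(t)}\le Ct^{-(m+1)/2}\qquad(t\ge1).
\]}

For every $m$ the lattice of saturated sub-sheaves of slope zero is the chain $0\subset\mathcal O\subset E$, and its weights predict $|\sigma|^2\asymp t^{-1/2}$. Theorem 5 also gives $\limsup_{t\to\infty}t\max_M|\Phi|\ge(m+1)/4$. So, even asymptotically, the constant in Theorem 1 is not bounded in terms of $(M,\omega)$ and the rank. We do not decide whether an iterated-logarithm expansion holds with other weights.

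Section 2 collects estimates along the flow. Section 3 contains the estimate on degrees. Theorem 4 is proved in Section 4, Theorems 1 and 3 and Corollary 2 in Section 5, and Theorem 5 in Section 6.

\section{Analytic preliminaries and basic estimates}

The positive constants $c,C$ may depend on $(M,\omega)$, $(E,\theta)$ and $H_0$, but never on time. We put $N=2n$ and $\Lambda=\Lambda_\omega$, and write $\langle\cdot,\cdot\rangle$ for the $L^2$ product. We abbreviate $\lambda_{(k)}=\lambda_1+\dots+\lambda_k$ and $\mu_{(k)}=\mu_1+\dots+\mu_k$.

The solution of $\partial_tg=-g\Phi$, $g(0)=Id$, is an isometry $(E,H(t))\to(E,H_0)$. Transporting everything by $g(t)$, we obtain the Yang-Mills-Higgs flow $(A(t),\theta(t))$. Put
\[
D''=\overline\partial_A+\theta,\qquad D'=\partial_A+\theta^*,\qquad R=(D'+D'')^2,\qquad F=F_A .
\]
Then $W=D''\Phi$, and the flow reads
\begin{equation}\label{ymh}
\partial_tD''=W,\qquad\partial_tD'=-D'\Phi .
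\end{equation}
For an endomorphism $\xi$ we write $|D\xi|^2$ for $|D'\xi|^2+|D''\xi|^2$. Both $|\Phi|$ and $|\theta|$ are bounded along the flow \cite[Lemmas 2.1 and 2.3]{LZ2}. Hence $|\Lambda F|\le C$ and $|F|\le|R|+C$.

The K\"ahler identities $(D')^*=\sqrt{-1}[\Lambda,D'']$ and $(D'')^*=-\sqrt{-1}[\Lambda,D']$ of \cite{Si} give, on sections of $\End E$,
\begin{equation}\label{kah}
(D')^*D'-(D'')^*D''=[\Phi,\cdot\,].
\end{equation}
They also give $(D'')^*R=D'\Phi$, because $D'R=D''R=0$. From $\partial_tR=D'D''\Phi-D''D'\Phi$ we get
\begin{equation}\label{evol}
\partial_t\Phi=-(D')^*D'\Phi-(D'')^*D''\Phi=-2(D'')^*W,\qquad \frac{d\cE}{dt}=-4\|W\|^2 .
\end{equation}

\statement{Lemma 6}{(1) $\frac d{dt}\|W\|^2\le C\|W\|^2$.

(2) Let $s\le1$ and suppose that $|R|\le4s^{-2}$ on $\mathcal P=B(x,s)\times[t-s^2,t]$. Then for $X=R$ and for $X=W$,
\[
|X|^2(x,t)\le Cs^{-N-2}\int_{\mathcal P}|X|^2 .
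\]

(3) $\max_M(\lambda_{(k)}-\mu_{(k)})(t+1)\le C\|\vec\lambda(t)-\vec\mu\|$ for $1\le k\le r$.}

\begin{proof}
Let $\Box=D''(D'')^*+(D'')^*D''$. Both $X=R$ and $X=W$ satisfy $D''X=0$, and the formulas above give
\[
\partial_tX=-2\Box X+[X,\Phi].
\]
This implies (1).

By the Weitzenb\"ock formula, $2\Box-\nabla^*\nabla$ has order zero. It consists of terms bounded by $C(1+|F|)$ and of terms linear in $\nabla\theta$ and $\nabla\theta^*$. Write the contribution of the latter to $\partial_t|X|^2$ as a divergence plus $O(|X||\nabla X|)$. We obtain
\[
(\partial_t-\triangle)|X|^2\le C(1+|R|)|X|^2+\operatorname{div}Y,\qquad|Y|\le C|X|^2 .
\]
Moser iteration gives (2).

For (3) we argue as \cite{CLZZ} does for $\theta=0$. At a point $(x,t)$ let $P$ be the projection onto eigenvectors for $\lambda_1,\dots,\lambda_k$. Extend $P$ by radial parallel transport, constantly in time. Then $\tr(P\Phi)\le\lambda_{(k)}$, with equality at $(x,t)$. At that point, (\ref{evol}) shows that $(\partial_t-\triangle)\tr(P\Phi)$ is minus the sum of the inner products of $[\theta,\Phi]$ with $[\theta,P]$ and of $[\theta^*,\Phi]$ with $[\theta^*,P]$. In an eigenbasis both are visibly nonnegative. So $\lambda_{(k)}$ is a subsolution of the heat equation in the barrier sense, and the heat kernel bound at time one gives (3).
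\end{proof}

Fix a refinement $0=S_0\subset S_1\subset\cdots$ of the Harder-Narasimhan filtration whose quotients $G_a=S_a/S_{a-1}$ are torsion-free and stable, each with the slope of the $Q_i$ in which it occurs. We use the following theorem of Li and Zhang.

\statement{Theorem 7 {\rm\cite[Theorem 1.1]{LZ2}}}{There are times $t_j\to\infty$ and a closed set $\Sigma$ of Hausdorff codimension at least $4$ such that $(A(t_j),\theta(t_j))$ converges, modulo unitary gauge transformations, in $C^\infty_{loc}(M\setminus\Sigma)$. The limit extends to a reflexive Higgs sheaf $E_\infty\cong\bigoplus_aG_a^{**}$, which is an orthogonal sum of reflexive Higgs sheaves with admissible Hermitian-Einstein metrics.}

Thus the limit $\Phi_\infty$ has constant eigenvalues $\vec\mu$, and its $\nu_i$-eigensheaf is isomorphic to the sum of the $G_a^{**}$ of slope $\mu(Q_i)$. By bounded convergence and (\ref{evol}), $\cE(t)$ decreases to $0$.

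Put $\Xi=\Phi-\Psi$. Call a saturated invariant sub-sheaf $S$ \emph{extremal} if, for some $i$, we have $E_{i-1}\subset S\subset E_i$ and $S/E_{i-1}$ is zero or has slope $\mu(Q_i)$. For such $S$ we have $\pi_S\in L^2_1$, and the Chern-Weil formula \cite[Lemma 3.2]{Si} reads
\begin{equation}\label{cw}
b_S:=\|D''\pi_S\|^2=\int_M\big(\tr(\pi_S\Phi)-\mu_{(\rank S)}\big)=\langle\Xi,\pi_S\rangle\le C\|\Xi\| .
\end{equation}
Consequently
\begin{equation}\label{split}
\cE=\|\Xi\|^2+2b,\qquad b:=\langle\Xi,\Psi\rangle=\sum_{i<l}(\nu_i-\nu_{i+1})b_{E_i}\ge0 .
\end{equation}
The Hoffman-Wielandt inequality gives $\|\vec\lambda-\vec\mu\|\le\|\Xi\|\le\sqrt{\cE}$.

In the rest of this section and in Section 3 we assume $n\ge2$. When $n=1$, we apply the results to the pull-back of the flow to the product of $M$ with an elliptic curve. The next two lemmas are versions of the monotonicity formula and the $\epsilon$-regularity theorem (compare \cite{HT,LZ2}). We need them on a time interval whose length does not shrink with the radius. Set
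\[
y(x,s,t)=s^{4-N}\int_{B(x,s)}|F(t)|^2 .
\]

\statement{Lemma 8}{We have $y\le C$. For all sufficiently small $s\le\ell$,
\begin{align}
y(x,s,t)&\le C\big(y(x,\ell,t)+\ell^4\big),\label{mon}\\
y(x,s,t)&\le C\big(y(x,2s,T)+|t-T|+s^4\big).\label{time}
\end{align}}

\begin{proof}
The form $\Theta=\tr(F\wedge F)$ is closed, and
\[
\Theta\wedge\frac{\omega^{n-2}}{(n-2)!}=(|F|^2-|\Lambda F|^2)\frac{\omega^n}{n!}.
\]
Hence $\|F\|\le C$. This proves $y\le C$ for $n=2$, where (\ref{mon}) is trivial.

Let $n\ge3$, and let $\varrho$ be the distance from $x$. Near $x$, the radial homotopy formula gives a primitive $\gamma=\frac12\varrho\,\iota_{\nabla\varrho}\omega+O(\varrho^2)$ of $\omega$. Apply Stokes' theorem to $\Theta\wedge\gamma\wedge\omega^{n-3}/(n-3)!$ on $B(x,s)$. The boundary integrand is
\[
\tfrac s2\big(|F'|^2-|\Lambda'F'|^2\big)+O(s^2|F|^2),
\]
where the primes denote restriction to the complex tangent hyperplane of the sphere. So $f(s)=\int_{B(x,s)}|F|^2$ satisfies
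\[
(N-4)f\le(s+Cs^2)\frac{df}{ds}+Cs^N .
\]
Therefore $\frac{d}{ds}(e^{Cs}s^{4-N}f)\ge-Cs^3$. This proves (\ref{mon}) and $y\le C$.

By (\ref{ymh}) and the Bianchi identity, $\partial_t\Theta=4\partial\overline\partial\tr(\Phi F)$, as in \cite{Do}. Let $\varphi$ be a cut-off function for $B(x,s)\subset B(x,2s)$. Then
\[
\Big|\frac d{dt}\int_M\varphi\,\Theta\wedge\omega^{n-2}\Big|\le Cs^{-2}\int_{B(x,2s)}|F|\le Cs^{N-4},
\]
which gives (\ref{time}).
\end{proof}

\statement{Lemma 9}{There are $\tau\in(0,\frac13]$ and $C_0$ such that for every $T\ge0$ there is a $1$-Lipschitz function $\rho:M\to(0,\sqrt\tau]$ with the following properties.

(a) $|R|\le4\rho(x)^{-2}$ on $B(x,\rho(x))\times[T+\tau,T+3\tau]$.

(b) For $0<s\le\ell$, the intersection of $\{\rho\le s\}$ with any ball of radius $\ell$ is covered by at most $C_0(\ell/s)^{N-4}$ balls of radius $s$.}

\begin{proof}
We first show that for small $\epsilon_0,\tau,s_1$ with $4s_1^2\le\tau$,
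\begin{equation}\label{epsreg}
s\le s_1,\ \ y(x,8s,T)\le\epsilon_0\ \Longrightarrow\ |R|\le4s^{-2}\text{ on }B(x,s)\times[T+\tau,T+3\tau].
\end{equation}
Since $\theta$ is holomorphic and $\theta$, $\Lambda F$ are bounded, $\triangle|\theta|^2\ge c|\nabla\theta|^2-C$. So $\int_{B(x',\ell)}|\nabla\theta|^2\le C\ell^{N-2}$. Together with Lemma 8, the hypothesis of (\ref{epsreg}) now gives
\[
\ell^{4-N}\int_{B(x',\ell)}|R(t)|^2\le C(\epsilon_0+\tau)
\]
for $x'\in B(x,2s)$, $\ell\le2s$ and $t\in[T,T+3\tau]$.

Fix $t_0\in[T+\tau,T+3\tau]$, and put $d(x',t)=\max(\dist(x',x),\sqrt{t_0-t})$ for $t\le t_0$. Let $(x',t')$ maximize $(2s-d)^2|R|$ on $\{d\le2s\}$. Suppose the maximum exceeds $4$, and put $\ell=|R(x',t')|^{-1/2}$. Then $|R|\le4\ell^{-2}$ on $B(x',\ell)\times[t'-\ell^2,t']$. Lemma 6(2) gives $1\le C(\epsilon_0+\tau)$, which is false for small $\epsilon_0,\tau$. This proves (\ref{epsreg}).

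Let $\rho(x)$ be the largest $s\le s_1$ for which the conclusion of (\ref{epsreg}) holds. It is positive and $1$-Lipschitz, and it satisfies (a). Property (b) is trivial for $s\ge s_1/2$. For smaller $s$, every $x'$ with $\rho(x')\le s$ has $y(x',16s,T)>\epsilon_0$. Take a maximal $s$-separated set of such points in the given ball. The balls $B(x',16s)$ have bounded overlap and lie in a ball of radius $17\ell$. Since $y\le C$, there are at most $C(\ell/s)^{N-4}$ of them.
\end{proof}

\section{The degree of an almost parallel sub-bundle}

Let $\rho$ be as in Lemma 9. The constants in this section do not depend on $T$. By (b), the part of $\{\rho\le s\}$ in a ball of radius $\ell\ge s$ has volume at most $Cs^4\ell^{N-4}$. We begin with an inequality of Fefferman-Phong type \cite{Fe}.

\statement{Lemma 10}{For every Lipschitz function $u$, we have $\|u/\rho\|^2\le C(\|\nabla u\|^2+\|u\|^2)$.}

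\begin{proof}
The volume bound gives $\int_{B(x,\ell)}\rho^{-3}\le C\ell^{N-3}$. Let $w>0$ solve $(1-\triangle)w=\rho^{-3}$. The Green function is at most $C\dist^{2-N}$. Summing over $B(x,\rho(x)/2)$ and the dyadic annuli around it, we get $w(x)\le C/\rho(x)$. Multiplying the equation by $u^2/w$ and integrating gives $\int\rho^{-3}u^2/w\le\|\nabla u\|^2+\|u\|^2$.
\end{proof}

The next lemma gains a factor $\rho$ over the trivial estimate. Its proof iterates a deformation of Federer-Fleming type \cite{FF}.

\statement{Lemma 11}{For every smooth closed $3$-form $\Gamma$ and every smooth $(N-3)$-form $\zeta$ on $M$,
\[
\Big|\int_M\Gamma\wedge\zeta\Big|\le C\|\zeta\|_{C^1}\int_M\rho\,|\Gamma| .
\]}

\begin{proof}
By a partition of unity, we may assume that $\zeta$ is supported in the unit ball of a coordinate ball $B_3\subset\mathbb R^N$, with $|\zeta|,|d\zeta|\le1$. After replacing $\rho$ by a fixed multiple, we may use the Euclidean metric. It suffices to change $\zeta$ by the differential of a compactly supported form so that $|\zeta|\le C\rho$.

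\emph{Step 1.} We claim that there is $\kappa\in(0,\frac12)$ such that for every $s\le\frac1{10}$ there is a smooth map $f:\mathbb R^N\to\mathbb R^N$ with
\begin{equation}\label{map}
|f(x)-x|\le s,\qquad|df|\le C,\qquad \rank df\le N-4\ \text{ on }B_2\cap\{\rho\le\kappa s\}.
\end{equation}

Put $a=s/((3^N+1)\sqrt N)$. Let $h:\mathbb R\to\mathbb R$ be smooth, with $|h(u)-u|\le a$, $|h'|\le C/\kappa$, and $h'=0$ outside the $\kappa a$-neighborhood of $a\mathbb Z$. Let $Y_\epsilon$ be the set of points having at least $N-3$ coordinates within $\epsilon a$ of $a\mathbb Z$. The map $\mathbf h(x)=(h(x_1),\dots,h(x_N))$ has rank at most $N-4$ outside $Y_\kappa$.

Consider the closed cubes $Q$ of the grid $a\mathbb Z^N$ that meet $B_2$. Choose bump functions $0\le\varphi_Q\le1$, equal to $1$ on $Q$ and supported in the interior of $3Q$, with $|d\varphi_Q|\le C/a$. Define
\[
\phi(x)=x+\sum_Q\varphi_Q(x)v_Q ,
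\]
where the $v_Q$ are independent and uniformly distributed in $[0,a]^N$. The Lipschitz constant of $\phi$ is bounded in terms of $N$. For $x\in Q$, the point $\phi(x)$ is uniformly distributed modulo $a\mathbb Z^N$. So it lies in $Y_\epsilon$ with probability at most $C\epsilon^{N-3}$.

By (b), the set $Q\cap\{\rho\le\kappa s\}$ is covered by $C\kappa^{4-N}$ balls of radius $2\kappa s$ centered in $Q$. If $\phi$ maps a point of this set into $Y_\kappa$, it maps one of the centers into $Y_{C\kappa}$. Call the latter event $\mathcal B_Q$. Its probability is at most $C\kappa^{4-N}\kappa^{N-3}=C\kappa$, with $C$ independent of $\kappa$ and $s$.

Each $\mathcal B_Q$ is independent of the family of all but at most $5^N$ of these events. The Lov\'asz local lemma \cite{EL} says that finitely many events can be avoided simultaneously if each has probability at most $1/(4k)$ and is independent of the family of all but $k$ others. So for a fixed small $\kappa$ we can avoid every $\mathcal B_Q$. Then $f=\mathbf h\circ\phi$ satisfies (\ref{map}).

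\emph{Step 2.} Put $s_j=\frac1{10}(\kappa/2)^j$, and let $f_j$ be the map for $s=s_j$. The straight-line homotopy gives operators $K_j$ on forms with
\[
\xi-f_j^*\xi=dK_j\xi+K_jd\xi,\qquad|K_j\xi|(x)\le Cs_j\sup_{B(x,s_j)}|\xi| .
\]
Choose smooth $0\le\chi_j\le1$ with $\chi_j=1$ near $\{\rho\le\kappa s_j\}$, $\chi_j=0$ on $\{\rho\ge s_j\}$, and $|d\chi_j|\le C/s_j$. Set $\zeta_0=\zeta$ and $\zeta_{j+1}=\zeta_j-d(\chi_jK_j\zeta_j)$. All these forms are supported in $B_2$, and $d\zeta_j=d\zeta$. Hence
\begin{equation}\label{iter}
\zeta_{j+1}=(1-\chi_j)\zeta_j+\chi_j(f_j^*\zeta_j+K_jd\zeta)-d\chi_j\wedge K_j\zeta_j .
\end{equation}

On $\{\rho\le\kappa s_j\}=\{\rho\le2s_{j+1}\}$ we have $f_j^*\zeta_j=0$, because $\zeta_j$ has degree $N-3$. There $\zeta_{j+1}=K_jd\zeta$, which does not involve $\zeta_j$. Therefore
\[
|\zeta_j|\le Cs_j\quad\text{on }\{\rho\le2s_j\},
\]
with $C$ independent of $j$. As $\rho$ is $1$-Lipschitz, (\ref{iter}) then gives $|\zeta_{j+1}|\le Cs_j$ on $\{\rho\le s_j\}$.

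Since $\min\rho>0$, the sequence $\zeta_j$ is eventually equal to some $\zeta_\infty$. Where $s_{j+1}<\rho\le s_j$ we have $\zeta_\infty=\zeta_{j+1}$, and where $\rho>s_0$ we have $\zeta_\infty=\zeta$. Thus $|\zeta_\infty|\le C\rho$.
\end{proof}

\statement{Lemma 12}{There is $\rho_0>0$, and for each $C_1$ a finite set $\cZ\subset\mathbb R$, with the following property. Let $\alpha$ be a smooth closed real $2$-form with periods in $2\pi\mathbb Z$ on an open set $U\subset M$. Let $\chi\in C_0^\infty(U)$ be equal to $1$ on $\{\rho\ge\rho_0\}$, and suppose $\int_M|\chi\alpha|\le C_1$. Then
\[
\dist\Big(\int_M\chi\alpha\wedge\frac{\omega^{n-1}}{(n-1)!},\ \cZ\Big)\le C\int_M\rho\,|d(\chi\alpha)| .
\]}

\begin{proof}
Fix closed oriented embedded surfaces $\Sigma_i$ whose classes form a basis of $H_2(M,\mathbb R)$. Fix also a smooth family of diffeomorphisms $\phi_v$, with $v$ in a closed Euclidean ball, such that $\phi_0=id$ and $v\mapsto\phi_v(x)$ is a submersion for every $x$. Composing the flows of finitely many vector fields gives such a family.

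The $s$-neighborhood $\mathcal N_s$ of $\bigcup\Sigma_i$ is covered by $Cs^{-2}$ balls of radius $2s$. If $\phi_v(\mathcal N_s)$ meets $\{\rho\le s\}$, then $\phi_v$ maps one of the centers into $\{\rho\le Cs\}$, a set of volume at most $Cs^4$. So such $v$ form a set of measure at most $Cs^2$. Hence for a fixed small $\rho_0$ there is always a $v$ with $\phi_v(\mathcal N_{\rho_0})\subset\{\rho>\rho_0\}$.

Fix Thom forms of the $\Sigma_i$ supported in $\mathcal N_{\rho_0}$, and let $\eta_i$ be their push-forwards by $\phi_v$. By the homotopy formula,
\[
\frac{\omega^{n-1}}{(n-1)!}=\sum_ic_i\eta_i+d\zeta,\qquad\|\zeta\|_{C^1}\le C,
\]
where the $c_i$ are fixed real numbers. The numbers $\int_M\chi\alpha\wedge\eta_i=\int_{\phi_v(\Sigma_i)}\alpha$ lie in $2\pi\mathbb Z$ and are bounded by $CC_1$. So $\int_M\chi\alpha\wedge\sum c_i\eta_i$ lies in a fixed finite set. Stokes' theorem and Lemma 11 bound the remaining term $\int_M\chi\alpha\wedge d\zeta$.
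\end{proof}

We now apply this to the eigenbundles of $\Phi$. A bar denotes the mean value over $M$, and $g_k=\bar\lambda_k-\bar\lambda_{k+1}\ge0$.

\statement{Proposition 13}{There is a finite set $\cZ\subset\mathbb R$ such that the function
\[
q(t)=\max_{1\le k<r}\ g_k(t)^2\,\dist(\bar\lambda_{(k)}(t),\cZ)
\]
satisfies, for every $T\ge0$,
\begin{equation}\label{quant}
\int_{T+2\tau}^{T+3\tau}q\,dt\le C\int_T^{T+1}\|W\|^2dt .
\end{equation}}

\begin{proof}
Take $\rho$ for the time $T$. Choose a finite Whitney cover by balls $B_i=B(x_i,\rho_i/8)$, where $\rho_i=\rho(x_i)$, such that the $\frac12B_i$ cover $M$ and the $2B_i$ have bounded overlap. Let $\varphi_i$ be a subordinate partition of unity with $|d\varphi_i|\le C/\rho_i$. Put
\[
\delta(t)=\sum_i\rho_i^N\sup_{B_i}|W(t)|^2 .
\]
Then $\|W\|^2\le C\delta$. For $t\in[T+2\tau,T+3\tau]$, Lemmas 6(2) and 9(a) give
\[
\rho_i^N\sup_{B_i}|W(t)|^2\le C\rho_i^{-2}\int_{t-\rho_i^2}^t\int_{2B_i}|W|^2 .
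\]
Integrating in $t$ and summing over $i$, we see that (\ref{quant}) holds with $\delta$ in place of $q$. It remains to prove $q(t)\le C\delta(t)$ for these $t$.

Fix $t$ and $k$ with $g=g_k>0$, and put $\epsilon=\delta/g^2$. We must show that $\dist(\bar\lambda_{(k)},\cZ)\le C\epsilon$. Since $\Phi$ is bounded, we may assume that $\epsilon$ is smaller than any fixed constant.

Let $u$ be the Euclidean distance from $\vec\lambda(x)$ to its mean value. We have $|\nabla\vec\lambda|\le|\nabla\Phi|\le C|W|$. Poincar\'e's inequality and Lemma 10 give $\|u/\rho\|^2\le C\delta$. Call $B_i$ \emph{bad} if $\sup_{B_i}u\ge g/4$. The oscillation of $u$ on $B_i$ is at most $C\rho_i\sup_{B_i}|W|$, so a bad ball satisfies
\[
g^2\rho_i^{N-2}\le C\int_{B_i}\rho^{-2}u^2+C\rho_i^N\sup_{B_i}|W|^2 .
\]
If $\Omega$ is the union of the bad balls, it follows that
\begin{equation}\label{bad}
\int_\Omega\rho^{-2}\le C\sum_{\rm bad}\rho_i^{N-2}\le C\epsilon .
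\end{equation}
In particular $\Omega\subset\{\rho<\rho_0\}$ when $\epsilon$ is small. Let $\chi$ be the sum of the $\varphi_i$ over the balls that are not bad. It has compact support in $U=\{u<g/4\}$. Moreover $1-\chi$ is supported in $\Omega$, and $|d\chi|\le C/\rho$.

On $U$ we have $\lambda_k-\lambda_{k+1}\ge g/2$. So the spectral projection $P$ of $\Phi$ for $\lambda_1,\dots,\lambda_k$ is smooth on $U$, and
\[
|\nabla P|+|[\theta,P]|\le C|W|/g .
\]
The form
\[
\alpha=\sqrt{-1}\,\tr(PF+P\,d_AP\wedge d_AP)
\]
is $2\pi$ times the first Chern form of the image of $P$. It satisfies $|\alpha|\le C|F|+C|W|^2/g^2$, so $\int|\chi\alpha|\le C$. Since $|F|\le C\rho^{-2}$, (\ref{bad}) gives
\[
\int_M\rho\,|d(\chi\alpha)|\le C\int_\Omega\big(\rho^{-2}+|W|^2/g^2\big)\le C\epsilon .
\]
Finally, $|\tr(P\Lambda[\theta,\theta^*])|\le C|[\theta,P]|^2$, since only the off-diagonal blocks of $\theta$ contribute to this trace. Thus $\Lambda\alpha=\lambda_{(k)}+k\lambda_E+O(|W|^2/g^2)$ on $U$. As $\Omega$ has volume at most $C\epsilon$,
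\[
\int_M\chi\alpha\wedge\frac{\omega^{n-1}}{(n-1)!}=V(\bar\lambda_{(k)}+k\lambda_E)+O(\epsilon).
\]
Lemma 12 completes the proof.
\end{proof}

\section{Proof of theorem 4}

Enlarge $\cZ$ to contain all the $\mu_{(k)}$; this only decreases $q$. Put $x_k=\bar\lambda_{(k)}-\mu_{(k)}$, so that $x_0=x_r=0$. We know that $x_k\to0$ as $t\to\infty$. Since $\cZ$ is finite, for large $t$ we have
\[
g_k^2|x_k|\le q\qquad(0<k<r).
\]
If $\mu_k>\mu_{k+1}$, then $g_k\ge c$ and $|x_k|\le Cq$. If $\mu_k=\mu_{k+1}$, then $g_k=2x_k-x_{k-1}-x_{k+1}$. In that case either $|x_k|\le q^{1/3}$, or this second difference lies in $[0,q^{1/3}]$.

So at every index either the value or the second difference of $(x_k)$ is $O(q^{1/3})$; recall that $q$ is bounded. Summing the second differences between consecutive indices of the first kind gives $\max_k|x_k|\le Cq^{1/3}$. By Poincar\'e's inequality and summation by parts,
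\begin{align}
\cE&=\sum_k\|\lambda_k-\bar\lambda_k\|^2+V\sum_k(x_k-x_{k-1})^2+2V\sum_{k<r}(\mu_k-\mu_{k+1})x_k\notag\\
&\le C(\|W\|^2+q)^{2/3}+C\|W\|^2.\label{Eq}
\end{align}

Let $T$ be large and put $\Delta=\cE(T)-\cE(T+1)=4\int_T^{T+1}\|W\|^2\le1$. By Proposition 13, there is $t\in[T,T+1]$ with $\|W(t)\|^2+q(t)\le C\Delta$. Then (\ref{Eq}) gives
\[
\cE(T)\le\cE(t)+\Delta\le C\Delta^{2/3}.
\]
Lemma 6(1) gives $\Delta\le C\|W(T)\|^2$, and the first inequality of (\ref{loj}) follows. Hence $\cE'\le-c\,\cE^{3/2}$, which gives $\cE\le Ct^{-2}$. Also $-(\cE^{1/4})'\ge c\|W\|$ as long as $\cE>0$, so
\begin{equation}\label{length}
\int_T^\infty\|W\|\,dt\le C\cE(T)^{1/4}\le CT^{-1/2}.
\end{equation}
By (\ref{ymh}), this is the assertion about length and $L^2$ convergence.

Let $x\notin\Sigma$. The curvatures $F(t_j)$ are uniformly bounded near $x$, so $y(x,16s,t_j)\le C_xs^4$ for small $s$. Since $\partial_t\Theta=2d\tr(\partial_tA\wedge F)$, a cut-off function $\varphi$ satisfies $|\frac d{dt}\int\varphi\,\Theta\wedge\omega^{n-2}|\le C_\varphi\|W\|$. By (\ref{length}), for a fixed small $s$ we get $y(x,8s,T)\le\epsilon_0$ for all large $T$. So $R$ is bounded near $x$ for all large times, by (\ref{epsreg}). Lemma 6(1) and (2) then give $|W(t)|\le C_x\|W(t-1)\|$ near $x$, and (\ref{length}) gives the locally uniform convergence. \hfill$\Box$

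\medskip

We record one more consequence. Since $\tr(\pi_S\Phi)\le\lambda_{(\rank S)}$, (\ref{cw}) gives $b_{E_i}\le Vx_{\rank E_i}$. Hence $b\le Cq$ for large $t$. Summing (\ref{quant}) over $T,T+\tau,T+2\tau,\dots$, we find that for large $T$
\begin{equation}\label{Iint}
\int_{T+1}^\infty I\,dt\le C\cE(T),\qquad\text{where } I:=\|W\|^2+b .
\end{equation}

\section{Proof of theorems 1 and 3}

The upper bound $\|\Xi\|\le C/t$ follows from Theorem 4 and (\ref{split}). For the lower bound we construct a family of almost parallel endomorphisms that accounts for all the parallel endomorphisms of the limit. Put $p_a=\pi_{S_a}-\pi_{S_{a-1}}$.

\statement{Lemma 14}{For large $t$ there is a family $\cT(t)\subset L^2_1(\End E)$ with the following properties. It consists of the $p_a$ and, for each pair $a<a'$ with $G_a^{**}\cong G_{a'}^{**}$, a section $\psi=p_{a'}\psi p_a$ and its adjoint. Every $\psi\in\cT(t)$ satisfies
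\begin{equation}\label{test}
|\psi|\le C,\qquad\|\psi\|\ge c,\qquad\|D\psi\|^2\le C\|\Xi\| .
\end{equation}
For all $\xi\in L^2_1(\End E)$,
\begin{equation}\label{poinc}
\|\xi\|\le C\sum_{\psi\in\cT(t)}|\langle\xi,\psi\rangle|+C\|D\xi\| .
\end{equation}}

\begin{proof}
The $p_a$ satisfy (\ref{test}) by (\ref{cw}). Let $\iota:G_a^{**}\to G_{a'}^{**}$ be an isomorphism of Higgs sheaves, with $a<a'$. For $s>0$ let $S\subset E\oplus E$ be the kernel of
\[
S_a\oplus S_{a'}\to G_{a'}^{**},\qquad(v,w)\mapsto s\,\iota[v]-[w].
\]
This is an extremal sub-sheaf of $E\oplus E$. By (\ref{cw}), $\|D\pi_S\|^2\le C\|\Xi\|$, with $C$ independent of $s$.

Off an analytic set, identify each $G_a$ with the image of $p_a$. Then $S$ is the orthogonal sum of $S_{a-1}\oplus S_{a'-1}$ and the graph of $s\iota$. The first column of $\pi_S$ therefore has the entries $\pi_{S_{a-1}}+X$ and $\psi$, where
\[
X=(1+s^2\iota^*\iota)^{-1}p_a,\qquad\psi=s\,\iota X .
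\]
Thus $X$ and $\psi$ are bounded, and $\|DX\|^2+\|D\psi\|^2\le C\|\Xi\|$. As $s$ runs from $0$ to $\infty$, the mean of $\tr X$ moves continuously from $\rank G_a$ to $0$. Choose $s$ so that it equals $\frac12$. Then
\[
|\psi|^2=\tr(X-X^2)\ge\tfrac14-(\tr X-\tfrac12)^2 .
\]
Poincar\'e's inequality gives $\|\psi\|^2\ge V/4-C\|\Xi\|$, which proves (\ref{test}).

The members of $\cT(t)$ are mutually orthogonal. Their number $d$ is the number of ordered pairs $(a,a')$ with $G_a^{**}\cong G_{a'}^{**}$. Let $\mathcal A$ be the space of endomorphisms of the limit in Theorem 7, over $M\setminus\Sigma$, that are killed by $D'$ and $D''$. They commute with $\Phi_\infty$ by (\ref{kah}). They extend to Higgs endomorphisms of $E_\infty$, by Shiffman's extension theorem \cite{Sh} and reflexivity. A nonzero morphism between stable reflexive Higgs sheaves of equal slope is an isomorphism, unique up to a scalar. Hence $\dim\mathcal A\le d$.

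Suppose that (\ref{poinc}) fails. Then there are times $t_j'\to\infty$ and sections $\xi_j$ with $\|\xi_j\|=1$, $\|D\xi_j\|\to0$, and $\langle\xi_j,\psi\rangle\to0$ for all $\psi\in\cT(t_j')$. By the Kato and Poincar\'e inequalities, $|\xi_j|\to V^{-1/2}$ in $L^2$. Truncating $\xi_j$ radially at norm $2V^{-1/2}$ does not increase $|D\xi_j|$, and changes $\xi_j$ by $o(1)$ in $L^2$. So we may assume that the $\xi_j$ are uniformly bounded.

By (\ref{length}), the Higgs pairs at times $t_j'$ and $t_j$ differ by $o(1)$ in $L^2$. So the $d+1$ bounded sequences given by $\xi_j$ and $\cT(t_j')$ also satisfy $\|D\,\cdot\,\|\to0$ for the operators at time $t_j$. Apply the gauge transformations of Theorem 7. By Rellich's theorem on compact subsets of $M\setminus\Sigma$ and the uniform bounds, a subsequence converges in $L^2(M)$. The limits are $d+1$ nonzero mutually orthogonal elements of $\mathcal A$, a contradiction.
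\end{proof}

We have $\|D\Xi\|^2\le CI$. So (\ref{split}) and (\ref{poinc}) give, for large $t$,
\begin{equation}\label{key}
\sqrt{\cE}\le C\sum_{\psi\in\cT(t)}|\langle\Xi,\psi\rangle|+C\sqrt I .
\end{equation}
Call a time $T$ \emph{slow} if $I(T)<\eta\,\cE(T)$. We fix $\eta>0$ so small that at a slow time the last term of (\ref{key}) is at most $\frac12\sqrt{\cE}$.

\medskip

\noindent{\bf Case 1.} There are no arbitrarily large slow times.

By (\ref{Iint}), $\eta L\,\cE(T+1+L)\le C\cE(T)$ for large $T$ and all $L>0$. Taking $L=2C/\eta$, we see that $\cE$ decays exponentially.

\medskip

\noindent{\bf Case 2.} There are arbitrarily large slow times.

Let $T$ be a large slow time. By (\ref{key}), there is $\psi\in\cT(T)$ with $|\langle\Xi(T),\psi\rangle|\ge c\sqrt{\cE(T)}$. We keep $\psi$ fixed as a section of the Hermitian bundle $\End(E,H_0)$. By (\ref{ymh}), (\ref{test}) and (\ref{length}), for all $t\ge T$,
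\begin{equation}\label{frozen}
\|D''(t)\psi\|\le\|D''(T)\psi\|+C\int_T^t\|W\|\le C\cE(T)^{1/4}.
\end{equation}

Fix a real polynomial $f$ with $f(\nu_i)=0$ and $f'(\nu_i)=1$ for all $i$, and put
\[
J(t)=\langle f(\Phi(t)),\psi\rangle .
\]
Up to $O(|\Xi|^2)$, the endomorphism $f(\Psi+\Xi)$ is the block-diagonal part of $\Xi$ with respect to the eigenspaces of $\Psi$. At time $T$ the section $\psi$ is block-diagonal. Hence
\[
J(T)=\langle\Xi(T),\psi\rangle+O(\cE(T)).
\]
By (\ref{evol}), $J'=-2\langle W,D''\tilde\psi\rangle$, where $\tilde\psi$ is a fixed linear combination of products $\Phi^i\psi\Phi^j$. So (\ref{frozen}) gives $|J'|\le C\|W\|^2+C\cE(T)^{1/4}\|W\|$. Since $\int_T^\infty\|W\|^2=\cE(T)/4$,
\[
|J(t)-J(T)|\le C\cE(T)+C\cE(T)^{3/4}(t-T)^{1/2}.
\]
On the other hand $|J(t)|\le C\|\vec\lambda(t)-\vec\mu\|$, because $f(\mu_k)=0$ for all $k$. Consequently there are $c_1,c_2>0$ such that, with $L(T)=c_1\cE(T)^{-1/2}$,
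\begin{equation}\label{persist}
\cE(t)\ge\|\vec\lambda(t)-\vec\mu\|^2\ge c_2\cE(T)\qquad\text{for }T\le t\le T+L(T).
\end{equation}

By (\ref{Iint}), some $T'\in[T+\frac12L(T),T+L(T)]$ has $I(T')\le C\cE(T)/L(T)$. For large $T$, (\ref{persist}) shows that $T'$ is again slow. Iterating, we obtain slow times $T_j\to\infty$ with
\[
\tfrac12L(T_j)\le T_{j+1}-T_j\le L(T_j).
\]
For $t\in[T_{j+1},T_{j+2}]$ we have $t\ge\frac12L(T_j)$. Applying (\ref{persist}) twice gives
\[
\|\vec\lambda(t)-\vec\mu\|^2\ge c_2^2\,\cE(T_j)\ge c\,t^{-2}.
\]
So the estimates of Theorem 3(2) hold in Case 2.

\medskip

To finish the proof of Theorem 3 it suffices to prove the following claim, since $\sqrt{\cE}$ is not integrable in Case 2.

\statement{Claim}{(i) If $\cE$ decays exponentially, then every $Q_i^{**}$ is poly-stable.

(ii) If every $Q_i^{**}$ is poly-stable, then $\int_0^\infty\sqrt{\cE}\,dt<\infty$.}

\noindent{\bf Proof of the Claim.} Here we work with the fixed Higgs bundle and the metrics $H(t)$. Let $Z$ be an analytic set of codimension at least two outside which the sub-sheaves under discussion are sub-bundles. For an extremal $S$ of rank $k$, the inclusion defines a holomorphic section $\sigma_S$ of $\bigwedge^kE\otimes(\det S)^{-1}$. We give $\det S$ a fixed Hermitian-Einstein metric and the Higgs field $\tr\theta|_S$, so that $D''\sigma_S=0$.

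(i) By Lemma 6(3), $\lambda_{(k)}\le\mu_{(k)}+Ce^{-ct}$. Integrating (\ref{flow}) gives
\begin{equation}\label{lower}
e^{2\mu_{(k)}t}|v|^2_{H(t)}\ge c|v|^2_{H_0}\qquad\text{for all }v\in\textstyle\bigwedge^kE .
\end{equation}
For $k=\rank E_i$, the Bochner formula and (\ref{flow}) give
\[
(\partial_t-\triangle)\big(e^{2\mu_{(k)}t}|\sigma_{E_i}|^2\big)=-2e^{2\mu_{(k)}t}|D'\sigma_{E_i}|^2\le0 .
\]
Hence $e^{2\mu_{(k)}t}\det(H(t)|_{E_i})$ is bounded above and below on compact subsets of $M\setminus Z$.

Let $H_i(t)$ be $e^{2\nu_it}$ times the induced metric on $Q_i$. Its determinant is then locally bounded. The induced norm of $[w]\in Q_i$ is $|v\wedge w|/|v|$, where $v$ spans $\det E_{i-1}$. So (\ref{lower}), with $k=\rank E_{i-1}+1$, bounds $H_i(t)$ locally from below. Thus the metrics $H_i(t)$ are uniformly equivalent to $H_i(0)$ on compact subsets of $M\setminus Z$.

Let $E_{i-1}\subset S_a\subset E_i$. The $H_i(t)$-orthogonal projections of $Q_i$ onto $S_a/E_{i-1}$ are induced by $\pi_{S_a}$. They are locally bounded, and $D''$ of them tends to zero in $L^2_{loc}$ by (\ref{cw}). A weak limit is a holomorphic projection onto $S_a/E_{i-1}$ commuting with $\theta$, and it extends across $Z$ to $Q_i^{**}$. So the filtration of $Q_i^{**}$ splits, and $Q_i^{**}$ is a sum of stable sheaves $G_a^{**}$.

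(ii) Let $S=S_a$, with $E_{i-1}\subset S\subset E_i$. By poly-stability, $(S/E_{i-1})^{**}$ has an invariant complement in $Q_i^{**}$. The preimage $S'\subset E_i$ of this complement is extremal. On $M\setminus Z$ consider
\[
\gamma=\frac{|\sigma_{E_i}|^2|\sigma_{E_{i-1}}|^2}{|\sigma_S|^2|\sigma_{S'}|^2},
\]
with the metrics on the determinant lines normalized compatibly with the isomorphism $\det S\otimes\det S'\cong\det E_i\otimes\det E_{i-1}$. Then $\gamma=|v\wedge v'|^2/(|v|^2|v'|^2)$, where $v$ and $v'$ span the top exterior powers of $S/E_{i-1}$ and $S'/E_{i-1}$. So $\gamma\le1$. Also $\log\gamma$ is integrable, since logarithms of norms of holomorphic sections are.

We have $\partial_t\log|\sigma_S|^2=-2\tr(\pi_S\Phi)$. By (\ref{cw}),
\[
2\int_0^t(b_S+b_{S'}-b_{E_i}-b_{E_{i-1}})=\int_M\log\gamma(t)-\int_M\log\gamma(0)\le C .
\]
The functions $b_{E_i}\le C\cE$ are integrable in time. Hence so is $B=\sum_ab_{S_a}$.

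We now estimate the right side of (\ref{key}). By (\ref{cw}), $|\langle\Xi,p_a\rangle|\le B$. Let $\psi=p_{a'}\psi p_a\in\cT(t)$ with $a<a'$, and put $\pi=\pi_{S_a}$. Then $\langle\Psi,\psi\rangle=0$ and $\psi=[\psi,\pi]$. By (\ref{kah}),
\[
\langle\Xi,\psi\rangle=\langle[\Phi,\pi],\psi\rangle=\langle D'\pi,D'\psi\rangle-\langle D''\pi,D''\psi\rangle .
\]
By (\ref{test}), this is at most $CB^{1/2}\cE^{1/4}$ in absolute value. The same bound holds for $\psi^*$. So (\ref{key}) gives
\[
\sqrt{\cE}\le C(B+\sqrt I).
\]
Finally, (\ref{Iint}) and $\cE\le Ct^{-2}$ give $\int_T^{2T}\sqrt I\le CT^{-1/2}$ for large $T$. Summing over dyadic $T$ shows that $\sqrt I$ is integrable, and (ii) follows. \hfill$\Box$

\medskip

\noindent{\bf Proof of Theorem 1.} In the semi-stable case $Q_1=E$, $\vec\mu=0$ and $\Psi=0$. By (\ref{evol}), $|\Phi|^2$ is a subsolution of the heat equation. As in \cite{LZ1}, this gives $\max_M|\Phi(t+1)|\le C\|\Phi(t)\|$. Theorem 3 now gives the assertions for large $t$. They extend to all $t\ge1$ because $\max_M|\Phi|$ is non-increasing. \hfill$\Box$

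\medskip

\noindent{\bf Proof of Corollary 2.} Theorem 1 and (\ref{flow}) give $(1+t)^{-C}H_0\le H(t)\le(1+t)^CH_0$. Taking $t$ to be a large multiple of $1/\epsilon$ proves the first assertion.

If $(E,\theta)$ is not poly-stable, some saturated invariant $S$ of slope $\mu(E)$ is not a direct summand. The $L^2$ endomorphisms that are almost everywhere projections onto $S$ form a closed affine subspace of $L^2(\End E)$. It is disjoint from the finite-dimensional space $\ker D''$, so it lies at positive distance from it. By ellipticity, $\|D''\pi\|_{H_0}\ge c$ for every $L^2_1$ projection $\pi$ onto $S$. For the $H$-orthogonal projection, (\ref{cw}) gives
\[
c^2\le\|D''\pi\|^2_{H_0}\le L^2\|D''\pi\|_H^2\le CL^2\epsilon . \eqno\Box
\]

\section{Proof of theorem 5}

The bundle $E$ exists by the Serre construction, since $H^2(\mathbb P^2,\mathcal O)=0$. It is semi-stable, being an extension of rank one sheaves of degree zero. The function $\tr\Phi$ solves the heat equation and has mean zero, so it decays exponentially. Hence $\det H(t)$ stays between two fixed metrics on $\det E$.

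Let $t$ be large, and put $a=\max_M|\sigma|^2_{H(t)}$ and $v=|\sigma|^2/a$. By the Bochner formula and Theorem 1,
\[
\triangle v\ge 2|\nabla\sigma|^2/a-C/t .
\]
Integration gives $\|\nabla\sigma\|^2\le Ca/t$, and hence $\|\nabla v\|^2\le C/t$. Green's formula at a maximum point of $v$ gives $1-\bar v\le C/t$. By the Sobolev inequality in real dimension four,
\begin{equation}\label{L4}
\int_M(1-v)^4\le Ct^{-2}.
\end{equation}

Put $\ell=C_1t^{-1/2}$, where $C_1\ge1$ will be chosen large, and take $\rho$ from Lemma 9 with $T=t-2\tau$. Since $N=4$, each set $\{\rho\le s\}$ is covered by $C_0$ balls of radius $s$. So for a fixed small $c>0$, the radii in $[\ell,2\ell]$ whose spheres about $z=0$ lie in $\{\rho>c\ell\}$ have measure at least $\ell/2$. Among these spheres choose one, $\mathbb S$, with $\int_{\mathbb S}|\nabla\sigma|^2\le Ca/(t\ell)\le Ca\ell$. Then
\begin{equation}\label{sphere}
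\int_{\mathbb S}|\nabla\sigma|\le C\sqrt a\,\ell^2 .
\end{equation}

For $x\in\mathbb S$, the curvature is at most $C\ell^{-2}$ on $B(x,c\ell)$. In a radial unitary gauge the connection form is then at most $C/\ell$, so the components of $\sigma$ satisfy $|\overline\partial\sigma|\le C\sqrt a/\ell$. By the Cauchy formula, $v$ is uniformly H\"older continuous at scale $\ell$ near $x$. If $v(x)\le\frac12$, then $v\le\frac34$ on a ball of radius comparable to $\ell$, and (\ref{L4}) gives $C_1^4\le C$. So for a fixed large $C_1$ we have $|\sigma|^2\ge a/2$ on $\mathbb S$.

Fix a holomorphic frame near $z=0$ in which $\sigma=(z_1,z_2^m)$. Let $\beta=(\beta_1,\beta_2)$ be a smooth section of $E^*$ off the origin with $\beta(\sigma)=1$. Then
\begin{equation}\label{res}
\int_{\mathbb S}(\beta_1\overline\partial\beta_2-\beta_2\overline\partial\beta_1)\wedge z_2^{m-1}dz_1\wedge dz_2=\pm4\pi^2 .
\end{equation}
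Indeed, two choices of $\beta$ differ by $u\cdot(-z_2^m,z_1)$ for a function $u$, and this changes the first factor by $\overline\partial u$. So the integral does not depend on $\beta$. For the Euclidean choice of $\beta$, the integrand is $1/m$ times the pull-back of the Bochner-Martinelli form by the map $\sigma$, which has degree $m$. This gives (\ref{res}).

Now take $\beta=H(t)(\cdot,\sigma)/|\sigma|^2_{H(t)}$. Since $\det H(t)$ is controlled, the first factor in (\ref{res}) is at most $C|\nabla\sigma|/|\sigma|^3$. By (\ref{sphere}),
\[
1\le C\,a^{-3/2}\cdot\sqrt a\,\ell^2\cdot\ell^{m-1}=C\ell^{m+1}/a .
\]
Hence $a\le Ct^{-(m+1)/2}$. \hfill$\Box$

\end{document}
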